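\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}\def\P{{\mathbb P}}
\def\X{{\mathcal X}}\def\L{{\mathcal L}}\def\F{{\mathcal F}}\def\Ch{{\mathfrak X}}
\def\al{\alpha}\def\om{\omega}\def\ga{\gamma}\def\Ga{\Gamma}\def\eps{\epsilon}
\DeclareMathOperator{\Bir}{Bir}\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gap}{gap}

\title{A Morse Lemma for Cremona groups, and the Anosov property\\
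for convex cocompact groups of outer automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove a Morse Lemma for regular sequences of rational maps of a
projective variety, in any dimension and characteristic. Degrees replace
singular values, and the Hodge index theorem replaces the geometry of the
symmetric space. This gives a theory of Anosov groups of birational maps:
they are word hyperbolic, have antipodal boundary maps and obey a
local-to-global principle. As the main application we show that the convex
cocompact subgroups of mapping class groups and of $\Out(F_\rho)$ are Anosov
for their natural actions on character varieties.
\end{abstract}

\tableofcontents

\section{Introduction}

In a Gromov hyperbolic space, quasigeodesics follow geodesics. Kapovich, Leeb
and Porti \cite{KLP} found the form of this principle which survives in
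higher rank symmetric spaces and euclidean buildings: a \emph{regular}
quasigeodesic follows a diamond. They deduced that a finitely generated linear
group is word hyperbolic and Anosov as soon as the ratio of two consecutive
singular values grows exponentially with word length. They also raised the
question what the Morse Lemma should be in other spaces.

The goal of this paper is to establish the lemma and its consequences for
groups of nonlinear transformations. The plane Cremona group acts on an
infinite dimensional hyperbolic space, and much of its theory rests on this
action \cite{Ca}. In higher dimension the natural space, formed by the big and
nef divisors on all birational models, contains higher dimensional flats and
comes with no symmetric space or building structure. We show that its regular
quasigeodesics are nevertheless stable.

Let $X$ be a projective variety of dimension $n\geq2$ over an algebraically
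closed field, with an ample divisor $H$. For a dominant rational map
$f:X\dashrightarrow X$ put
$$\deg_k(f)=\frac{((f^*H)^k\cdot H^{n-k})}{(H^n)},\qquad
\gap_k(f)=\log\frac{\deg_k(f)^2}{\deg_{k-1}(f)\deg_{k+1}(f)} .$$
Throughout, $1\leq k\leq n-1$. For a monomial map given by a matrix with
singular values $\sigma_1\geq\dots\geq\sigma_n$, the gap is
$\log(\sigma_k/\sigma_{k+1})$ up to a bounded error. Degrees are
submultiplicative up to a constant, but they can drop drastically under
composition. Our first result says that along regular sequences they do not.

\begin{thm}[Morse Lemma]\label{thm:A}
Let $f_1,\dots,f_m$ be dominant rational self-maps of $X$ with
$\deg_1(f_i)\leq d$, and put $F_{ij}=f_j\circ\dots\circ f_{i+1}$. Suppose that
$\gap_k(F_{ij})\geq a(j-i)-b$ for all $i<j$, where $a>0$. Then
$$C^{-1}\leq\frac{\deg_k(F_{il})}{\deg_k(F_{ij})\deg_k(F_{jl})}\leq C
\qquad(i<j<l)$$
with a constant $C$ depending only on $n,d,a,b$.
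\end{thm}

We call a birational action of a finitely generated group $\Ga$ on $X$
\emph{$k$-Anosov} if there are $a>0$ and $b\geq0$ such that
\begin{equation}\label{eq:anosov}
\gap_k(\ga)\geq a|\ga|-b\qquad\text{for all }\ga\in\Ga ,
\end{equation}
where $|\cdot|$ is a word length. The condition does not depend on $H$ or on
the birational model. The next result is the counterpart of
\cite[Theorem 1.4]{KLP}; see Theorems~\ref{thm:hyp} and~\ref{thm:bd} for
the precise statements.

\begin{thm}[Hyperbolicity and boundary map]\label{thm:B}
A group with a $k$-Anosov birational action is word hyperbolic. The normalized
codimension $k$ classes $(\ga^{-1})^*H^k$ extend continuously to
$\partial_\infty\Ga$. The resulting boundary map is a projectively equivariant
embedding, and it is antipodal.
\end{thm}

The Anosov property is detected by finitely many degrees. Consequently, it
passes to almost all members of a family (Theorem~\ref{thm:ltg} and
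Corollary~\ref{cor:spec}).

\begin{thm}[Local-to-global principle and specialization]\label{thm:C}
(i) Given $n,d,b$ and $a>a'>0$, there is $N$ with the following property. If
the generators of $\Ga$ and their inverses have $\deg_1\leq d$, and
\eqref{eq:anosov} holds for $|\ga|\leq N$, then it holds for all $\ga$ with
$a'$ in place of $a$.

(ii) A $k$-Anosov action on the generic fiber of a family specializes to
$k$-Anosov actions on all fibers over a dense open subset of the base. In
particular, an Anosov subgroup of $\Bir(\P^n_{\mathbb Q})$ remains Anosov
modulo all but finitely many primes.
\end{thm}

Convex cocompactness has been carried beyond rank one in two other directions.
Following Farb and Mosher \cite{FM}, a subgroup of the mapping class group
$\Mod(S)$ of a closed surface $S$ of genus $\geq2$ is convex cocompact if its
orbits in Teichm\"uller space are quasiconvex. Following \cite{HH,DT}, a
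finitely generated subgroup of $\Out(F_\rho)$, $\rho\geq3$, is convex
cocompact if its orbit maps to the free factor graph are quasiisometric
embeddings. Both notions were developed in analogy with Kleinian groups. Our
main application is that they are instances of \eqref{eq:anosov}. Let $\pi$ be
$\pi_1(S)$ or $F_\rho$, and let $\Ch$ be its $\SL(2,\C)$-character variety.

\begin{thm}[Convex cocompact implies Anosov]\label{thm:D}
Every convex cocompact subgroup of $\Mod(S)$ or of $\Out(F_\rho)$ is
$1$-Anosov for its action on $\Ch$.
\end{thm}

Recall that the dynamical degrees of $f$ are
$\lambda_k(f)=\lim_m\deg_k(f^m)^{1/m}$.

\begin{cor}\label{cor:E}
(i) A finitely generated subgroup of $\Mod(S)$ is convex cocompact if and only
if it is $1$-Anosov on $\Ch$ and its elements of infinite order are
pseudo-Anosov.

(ii) Pseudo-Anosov mapping classes and fully irreducible outer automorphisms
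satisfy $\lambda_2<\lambda_1^2$ on $\Ch$.
\end{cor}

\noindent{\bf Strategy of the proof.}
Fix all but two factors in an intersection product of big and nef classes. The
remaining bilinear form is Lorentzian, so it satisfies Ptolemy's inequality. If
the gap between two classes $x,y$ is large, one of the three terms in this
inequality is negligible. It follows that the mixed second differences of
$\log(x^{n-k}y^k)$ are exponentially small in the gap. Summing them over a
rectangle gives the Morse Lemma. Nothing else about $X$ is used, so we work
axiomatically. The axioms also hold for the symmetric space of $\SL(n,\C)$,
where we get a short proof of the hyperbolicity theorem of \cite{KLP}.

For Theorem~\ref{thm:D} we need an upper bound for $\deg_2$. Each divisor at
infinity of $\Ch$ gives an action of $\pi$ on a tree, and pole orders of traces
are translation lengths. Along a convex cocompact group, long curves follow
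the leaves of a recurrent lamination. We show that the growth of the leaves in
\emph{all} trees at once is controlled by a \emph{single} element $g\in\pi$.
The polar divisor of $\tr_g$ is pulled back from $\P^1$ and has square zero.
This makes $\deg_2$ much smaller than $\deg_1^2$.

\medskip\noindent{\bf Organization of the paper.}
Section~\ref{sec:prelim} introduces the spaces, and section~\ref{sec:geom}
contains the basic inequalities. Section~\ref{sec:morse} proves
Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}. Section~\ref{sec:char}
treats character varieties.

\begin{rem}[Earlier work]
In the linear case, the local-to-global principle is due to \cite{KLP0}, and
another proof of the Morse Lemma for $\SL(n,\R)$ is in \cite{BPS}. For the
iterates of a single rational map, Dang and Favre \cite{DF} obtained a spectral
gap from the hypothesis $\lambda_2<\lambda_1^2$. Xie \cite{Xi} estimated
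dynamical degrees from finitely many mixed degrees and proved that they are
semicontinuous; Theorem~\ref{thm:C} is in the same spirit. Hu \cite{Hu} studies
the degree growth of one map from an axiomatic Hodge index property close to
ours. The inequalities in Lemmas~\ref{lem:ptol} and~\ref{lem:sub} are not new:
see \cite{BHKL} for the relation between Lorentzian polynomials and triangle
inequalities for Pl\"ucker terms, and \cite{Da} for submultiplicativity. The
decay in Lemma~\ref{lem:key} is a directional form of strong bolicity, cf.\
\cite{NS}. The first dynamical degree on character varieties was studied by
Hadari \cite{Ha}, also by means of trees. Lemma~\ref{lem:onecurve} is modelled
on Lenz's uniform subadditive ergodic theorem for linearly recurrent subshifts
\cite{Le}.
\end{rem}

\begin{rem}[Scope]
Our Morse Lemma is an additivity statement: regular sequences are coarse
geodesics for a Finsler type distance. We do not embed the space of divisors in
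a building, and we do not settle the question in \cite{KLP} for arbitrary
CAT(0) spaces. For $\Out(F_\rho)$ we prove no converse to Theorem~\ref{thm:D}.
\end{rem}

\section{Preliminaries}\label{sec:prelim}

\subsection{Intersection spaces}

\begin{dfn}[Intersection space]
An \emph{intersection space} of degree $n\geq2$ is a set $\X$ with a symmetric
function $\X^n\to(0,\infty)$, written $(x_1\cdots x_n)$, such that $(x^n)=1$
for all $x$ and the following holds. For every $c\in\X^{n-2}$, the kernel
$(x,y)\mapsto(x\,y\,c)$ has at most one positive eigenvalue on each finite
subset of $\X$.
\end{dfn}

We treat tuples as multisets and write their union as a product. Group actions
on $\X$ are required to preserve the intersection numbers.

\medskip\noindent{\bf Divisors.}
Consider $\R$-Cartier divisors on the normal projective birational models of
$X$, each identified with its pullbacks to higher models. Intersection numbers
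are computed on a common model. We write $D\leq D'$ if
$\ord_vD\leq\ord_vD'$ for all divisorial valuations $v$. This implies the same
inequality for intersection numbers with nef divisors. Let $\X(X)$ be the set
of big and nef divisors with $(x^n)=1$. Their intersection numbers are
positive. If the factors of $c$ are very ample, the signature condition is the
Hodge index theorem on a resolution of a general complete intersection
surface. The general case follows by scaling and taking limits. So $\X(X)$ is
an intersection space, and $\ga\in\Bir(X)$ acts on it by $(\ga^{-1})^*$.

\medskip\noindent{\bf Matrices and convex bodies.}
The positive hermitian $n\times n$ matrices of determinant one form an
intersection space under the mixed discriminant, by Alexandrov's inequality.
This is the symmetric space of $\SL(n,\C)$. Likewise, the convex bodies of
volume one in $\R^n$ form an intersection space under the mixed volume, by the
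Alexandrov--Fenchel inequality.

\subsection{Distances and regularity}

For $x,y\in\X$ define
$$\om_j(x,y)=\log(x^{n-j}y^j)\quad(0\leq j\leq n),\qquad
\al_k=2\om_k-\om_{k-1}-\om_{k+1},\qquad d=\max_j\om_j .$$
Then $\om_0=\om_n=0$ and $\om_j(y,x)=\om_{n-j}(x,y)$, so $d$ is symmetric. In
the symmetric space, $\om_j$ and $\al_k$ are twice the fundamental weights and
the simple roots of the Cartan projection, up to bounded error.

\begin{dfn}[Regular sequence, Anosov action]
Let $a>0$ and $b\geq0$. A finite or infinite sequence $(x_i)$ is
\emph{$(R,a,b)$-regular} for the index $k$ if $d(x_i,x_{i+1})\leq R$ and
$\al_k(x_i,x_j)\geq a(j-i)-b$ for $i<j$. An action of a finitely generated
group is \emph{$k$-Anosov} if $\al_k(o,\ga o)\geq a|\ga|-b$ for some base point
$o$ and some $a,b$.
\end{dfn}

For $\X(X)$ and $o$ proportional to $H$ this is condition \eqref{eq:anosov}.

\section{Geometry of intersection spaces}\label{sec:geom}

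\begin{lem}[Ptolemy inequality]\label{lem:ptol}
Fix $c\in\X^{n-2}$ and write $\langle x,y\rangle=(x\,y\,c)$. Then
$\langle x,y\rangle^2\geq\langle x,x\rangle\langle y,y\rangle$ and
$$\sqrt{\langle x,y\rangle\langle x',y'\rangle}\leq
\sqrt{\langle x,y'\rangle\langle x',y\rangle}+
\sqrt{\langle x,x'\rangle\langle y,y'\rangle}.$$
\end{lem}
\begin{proof}
By the signature condition, the four points can be represented by vectors in
Minkowski space $\R^{1,3}$ with the given products. The products are positive,
so the vectors lie in one timelike cone. The first assertion is the reverse
Cauchy--Schwarz inequality.

Null vectors $t(1,\theta)$ and $t'(1,\theta')$, with $\theta,\theta'\in S^2$,
have product $\frac12tt'|\theta-\theta'|^2$. For four of them the second
assertion is therefore Ptolemy's inequality in $\R^3$. In general, write each
of the four vectors as a sum of null vectors on the boundary of the cone. The
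three radicands become sums over the same set of quadruples, and the triangle
inequality in $\ell^2$ finishes the proof.
\end{proof}

Thus $j\mapsto\om_j(x,y)$ is concave. In particular,
\begin{equation}\label{eq:concave}
\om_j\geq0\qquad\text{and}\qquad0\leq\al_k\leq2\om_k .
\end{equation}

\begin{lem}[Submultiplicativity]\label{lem:sub}
For $x\in\X$ and multisets $S,T$ with $|S|+|T|\leq n$,
$$(S\,T\,x^{n-|S|-|T|})\leq4^{|S||T|}\,(S\,x^{n-|S|})\,(T\,x^{n-|T|}).$$
\end{lem}
\begin{proof}
Put $\phi(U)=\log(U\,x^{n-|U|})$, so that $\phi(\emptyset)=0$. Ptolemy's
inequality gives
$\langle x,x\rangle\langle s,t\rangle\leq4\langle x,s\rangle\langle x,t\rangle$.
Hence $\phi(Ust)-\phi(Us)-\phi(Ut)+\phi(U)\leq\log4$ whenever $|U|\leq n-2$.
Order $S$ and $T$, and sum this inequality over all $s\in S$, $t\in T$, with
$U$ consisting of the predecessors of $s$ and of $t$.
\end{proof}

We record two special cases. Taking $y$ as the base point, we get the triangle
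inequality
\begin{equation}\label{eq:tri}
\om_j(x,z)\leq\om_j(x,y)+\om_j(y,z)+C_0,\qquad C_0=n^2 .
\end{equation}
Taking $|S|=n-1$ and $|T|=1$, we get
\begin{equation}\label{eq:repl}
|\log(S\,x')-\log(S\,x)|\leq d(x,x')+(n-1)\log4 .
\end{equation}
In particular, the Anosov property does not depend on the base point.

The following estimate drives everything else.

\begin{lem}[Decay of cross ratios]\label{lem:key}
Let $S,S'$ be multisets of $n-k$ points at distance $\leq R$ from $x$, and let
$T,T'$ be multisets of $k$ points at distance $\leq R$ from $y$. Then
$$\left|\log\frac{(S\,T)(S'\,T')}{(S\,T')(S'\,T)}\right|
\leq C(n,R)\,e^{-\al_k(x,y)/2}.$$
\end{lem}
\begin{proof}
Pass from $S$ to $S'$ and from $T$ to $T'$ one point at a time. The logarithm
splits into $k(n-k)$ terms of the same form, in each of which $S=S_0s$,
$S'=S_0s'$, $T=T_0t$ and $T'=T_0t'$. For such a term take $c=S_0T_0$. By
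Lemma~\ref{lem:ptol},
$$\Bigl|\sqrt{\langle s,t\rangle\langle s',t'\rangle}-
\sqrt{\langle s,t'\rangle\langle s',t\rangle}\Bigr|
\leq\sqrt{\langle s,s'\rangle\langle t,t'\rangle}.$$
By \eqref{eq:repl}, both roots on the left are comparable to
$e^{\om_k(x,y)}$, and the right side is comparable to
$e^{(\om_{k-1}(x,y)+\om_{k+1}(x,y))/2}$, with constants depending on $n,R$.
Now use $|\log u-\log u'|\leq|u-u'|/\min(u,u')$.
\end{proof}

\section{Regular implies Morse}\label{sec:morse}

\subsection{The Morse Lemma}

\begin{thm}[Morse Lemma]\label{thm:morse}
There is $D=D(n,R,a,b)$ such that every $(R,a,b)$-regular sequence satisfies
$$|\om_k(x_i,x_l)-\om_k(x_i,x_j)-\om_k(x_j,x_l)|\leq D\qquad(i\leq j\leq l).$$
For a given triple, the lower bound on $\al_k(x_p,x_q)$ is only needed for
$i\leq p<q<l$.
\end{thm}
\begin{proof}
Write $w(p,q)=\om_k(x_p,x_q)$. Since $w(j,j)=0$, the expression to be
estimated is
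$$\sum_{p=i}^{j-1}\sum_{q=j}^{l-1}
\bigl(w(p,q+1)-w(p,q)-w(p+1,q+1)+w(p+1,q)\bigr).$$
By Lemma~\ref{lem:key}, the term indexed by $(p,q)$ has absolute value at most
$Ce^{(b-a(q-p))/2}$. At most $m$ terms have $q-p=m$. So we can take
$D=Ce^{b/2}\sum_{m\geq1}me^{-am/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $x_j\in\X(X)$ be the normalization of $F_{0j}^*H$, with $F_{00}$ the
identity. Pullback by $f$ multiplies intersection numbers by $\deg_n(f)$.
Therefore
$$\om_q(x_i,x_j)=\log\deg_q(F_{ij})-\tfrac qn\log\deg_n(F_{ij})$$
for all $q$, and $\al_k(x_i,x_j)=\gap_k(F_{ij})$. By concavity,
$\deg_q\leq\deg_1^q$, so the steps are bounded by $n\log d$. Since $\deg_n$ is
multiplicative, Theorem~\ref{thm:morse} gives the claim.
\end{proof}

\subsection{The local-to-global principle}

\begin{thm}\label{thm:ltg}
For $n,R,b$ and $a>a'>0$ there is $N$ such that the following holds. If
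$d(x_i,x_{i+1})\leq R$ for all $i$, and $\al_k(x_i,x_j)\geq a(j-i)-b$ for
$0<j-i\leq N$, then the sequence is $(R,a',b)$-regular.
\end{thm}
\begin{proof}
Put $D=D(n,R,a',b)$ and $E=2D+2C_0$. Choose $N\geq3$ with
$(a-a')N/3\geq E+b$. We prove by induction on $l-i$ that
\begin{equation}\label{eq:ind}
\al_k(x_i,x_l)\geq a'(l-i)+E\qquad\text{if }l-i\geq N/3 .
\end{equation}
For $l-i\leq N$ this follows from the hypothesis. Let $l-i>N$, and choose $j$
with $j-i$ and $l-j$ both at least $N/3$. By induction and the hypothesis, all
shorter pairs satisfy the $(R,a',b)$-regularity inequality. So
Theorem~\ref{thm:morse} applies to $(i,j,l)$. Combining it with
\eqref{eq:tri} for $\om_{k\pm1}$, we obtain
$$\al_k(x_i,x_l)\geq\al_k(x_i,x_j)+\al_k(x_j,x_l)-2D-2C_0\geq a'(l-i)+E.\qedhere$$
\end{proof}

Applied to the images of word geodesics, this is Theorem~\ref{thm:C}(i). Here
is the precise form of part (ii).

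\begin{cor}[Specialization]\label{cor:spec}
Let $B$ be an integral noetherian scheme and $\mathbf X\to B$ a flat projective
morphism with geometrically integral fibers. A $k$-Anosov birational action on
the generic fiber induces a $k$-Anosov birational action on every geometric
fiber over some dense open subset of $B$.
\end{cor}
\begin{proof}
Use a relatively ample $H$. After shrinking $B$, each generator is an
isomorphism between fiberwise dense open subsets of $\mathbf X$. Every word is
then defined on a fiberwise dense open subset, so all relations persist and the
action specializes. Take $N$ from Theorem~\ref{thm:C}(i) for the constants of
the generic fiber and $a'=a/2$. Shrink $B$ so that the graphs of the finitely
many elements of length $\leq N$ are flat with geometrically integral fibers.
Their degrees are then constant on $B$, and Theorem~\ref{thm:C}(i) applies to
each fiber.
\end{proof}

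\subsection{Hyperbolicity and the boundary map}

\begin{thm}[Hyperbolicity]\label{thm:hyp}
Let $Z$ be a connected graph and $z\mapsto x_z$ a map from its vertices to
$\X$. Suppose that $d(x_z,x_{z'})\leq R$ for adjacent vertices and that
$\al_k(x_z,x_{z'})\geq a\,d_Z(z,z')-b$ for all $z,z'$. Then $Z$ is Gromov
hyperbolic, with a constant depending only on $n,R,a,b$.
\end{thm}
\begin{proof}
Write $w(z,z')=\om_k(x_z,x_{z'})$. Geodesics of $Z$ give regular sequences in
both directions, and $w\geq(a\,d_Z-b)/2$ by \eqref{eq:concave}. Fix an integer
$s$ with $2as-b-2D\geq1$.

Let $p$ be a vertex on the side $gh$ of a geodesic triangle, at distance $r>s$
from the other two sides. Let $g'\in gp$ and $h'\in ph$ have distance $s$ from
$p$, and put
$$\beta(q)=w(q,h')-w(q,g').$$
The Morse Lemma gives $\beta(g)\geq w(g',h')-D$ and
$\beta(h)\leq-w(h',g')+D$. Hence $\beta(g)-\beta(h)\geq1$.

On the other hand, Lemma~\ref{lem:key} gives
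$|\beta(q)-\beta(q')|\leq Ce^{-a\,d_Z(q,p)/2}$ for adjacent $q,q'$, with $C$
depending only on $n,R,a,b$. A geodesic has at most $2m+1$ vertices at
distance $m$ from $p$. Summing along the other two sides, we get
$$1\leq2C\sum_{m\geq r}(2m+1)e^{-am/2},$$
which bounds $r$.
\end{proof}

In particular, a group $\Ga$ with a $k$-Anosov action is word hyperbolic. As
usual, we identify a class of codimension $k$ with its intersection numbers.
For $\ga\in\Ga$ define the normalized class
$$\xi_\ga:\X^{n-k}\to(0,\infty),\qquad
\xi_\ga(S)=\frac{(S\,(\ga o)^k)}{(o^{n-k}(\ga o)^k)} .$$
Such functions carry the topology of pointwise convergence. The intersection
number of the normalized classes of complementary codimensions is
$$P(\ga,\ga')=\frac{((\ga o)^{n-k}(\ga'o)^k)}
{((\ga o)^{n-k}o^k)\,(o^{n-k}(\ga'o)^k)} .$$
Let $(\ga|\ga')$ denote the Gromov product at $1$ in the Cayley graph.

\begin{thm}[Boundary map]\label{thm:bd}
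The map $\ga\mapsto\xi_\ga$ extends continuously to $\partial_\infty\Ga$. The
extension is equivariant up to scalars and embeds $\partial_\infty\Ga$. It is
antipodal in the following sense: if $\ga\to\zeta$ and $\ga'\to\zeta'$, then
$P(\ga,\ga')$ stays bounded away from $0$ when $\zeta\neq\zeta'$, and tends to
$0$ when $\zeta=\zeta'$.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:key}, $\log\xi_\ga(S)$ changes by at most $C_Se^{-a|\ga|/2}$
along an edge at $\ga$. A geodesic from $\ga$ to $\ga'$ keeps distance at least
$(\ga|\ga')$ from $1$. Hence
$$|\log\xi_\ga(S)-\log\xi_{\ga'}(S)|\leq
C_S\sum_{m\geq(\ga|\ga')}(2m+1)e^{-am/2}.$$
This gives the continuous extension. Equivariance up to scalars passes to the
limit.

Let $p$ be a vertex uniformly close to all three sides of a triangle with
vertices $1,\ga,\ga'$, so that $|p|=(\ga|\ga')+O(1)$. Apply the Morse Lemma and
\eqref{eq:repl} to each side. The terms involving $\ga$ and $\ga'$ cancel, and
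we are left with
$$-\log P(\ga,\ga')=\om_k(o,po)+\om_k(po,o)+O(1).$$
The right side lies between $a|p|-C$ and $C|p|+C$, which proves antipodality.
If $\zeta\neq\zeta'$ and $\ga\to\zeta$, it follows that
$\xi_\zeta((\ga o)^{n-k})/\xi_{\zeta'}((\ga o)^{n-k})\to0$. So the boundary map
is injective, and it is an embedding by compactness.
\end{proof}

This completes the proof of Theorem~\ref{thm:B}.

\section{Actions on character varieties}\label{sec:char}

\subsection{Degrees and trees}

Fix a standard generating set of $\pi$. Let $\|g\|$ be the minimal word length
in the conjugacy class of $g$, and let $A$ be the set of elements of word
length at most three. For $\psi\in\Out(\pi)$ put
$\|\psi\|=\max_{g\in A}\|\psi(g)\|$. Let $Y_0$ be the standard rose if $\pi$ is
free, and $S$ with a fixed hyperbolic metric otherwise.

The variety $\Ch$ is irreducible (see \cite{RBC} for surface groups), and the
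traces $\tr_g$, $g\in A$, embed it in affine space. Let $n$ be its dimension
and $X$ the normalization of its projective closure. For a finite set
$B\subset\pi$, let $D_B$ be the pullback of the hyperplane at infinity under
the map $(\tr_g)_{g\in B}$. It is a nef divisor on a model of $X$, and
$$\ord_vD_B=\max\bigl(0,\max_{g\in B}-v(\tr_g)\bigr).$$
The divisor $H=D_A$ is ample on $X$, and $\psi H=D_{\psi A}$. Let $o\in\X(X)$
be its normalization. For a single element $g$, the divisor $D_g$ is pulled
back from $\P^1$. Thus
\begin{equation}\label{eq:sq}
(D_g^2\cdot H^{n-2})=0 .
\end{equation}

The tautological character is the character of a representation
$\pi\to\SL(2,K)$, where $K$ is a finite extension of $\C(\Ch)$. Each divisorial
valuation $v$ extends to $K$ and yields an action of $\pi$ on a tree
$\mathcal T_v$, with translation lengths
$$\ell_v(g)=2\ord_vD_g ;$$
see \cite{CS}. We regard $\mathcal T_v$ as a metric tree.

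Put $L=2\ord_vH$. For a generator $s$, the points moved by at most $L$ form a
subtree. These subtrees intersect pairwise, because generators $s,s'$ whose
minimal sets have distance $t>0$ satisfy
$\ell_v(ss')=\ell_v(s)+\ell_v(s')+2t$. So they have a common point. This has
two consequences. First,
\begin{equation}\label{eq:Dg}
D_g\leq\|g\|H .
\end{equation}
Second, there is an equivariant $CL$-Lipschitz map
$\tilde Y_0\to\mathcal T_v$, with $C$ independent of $v$. To construct it,
triangulate $Y_0$, send vertices to the orbit of the common point, and send
edges to segments and triangles to tripods.

\begin{lem}\label{lem:deg1}
$\om_1(o,\psi o)=\log\|\psi\|+O(1)$ for all $\psi\in\Out(\pi)$.
\end{lem}
\begin{proof}
The upper bound follows from \eqref{eq:Dg}. For the lower bound it suffices to
show that $\|g\|\leq Cm$, where $m=(D_g\cdot H^{n-1})$. The poles of $\tr_g$ on
$X$ lie in the support of $H$ and have order at most $m$. So $\tr_g$ is a
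section of $mH$. Since $X$ is compact,
\begin{equation}\label{eq:growth}
|\tr_g|\leq C_g\bigl(1+\max_{h\in A}|\tr_h|\bigr)^m\qquad\text{on }\Ch .
\end{equation}

If $\pi$ is free, send the generators to conjugates of
$\operatorname{diag}(t,t^{-1})$ whose eigenlines are fixed and pairwise
distinct. Then $\tr_g$ has degree $\|g\|$ in $t$, and $t\to\infty$ gives
$\|g\|\leq3m$.

If $\pi=\pi_1(S)$, precompose a Fuchsian representation with high powers of the
Dehn twist about a simple closed curve $c$. Then \eqref{eq:growth} gives
$i(g,c)\leq m\max_{h\in A}i(h,c)$. Sum over a finite filling system of curves
$c$. The total intersection number with such a system is comparable to $\|g\|$.
\end{proof}

\subsection{Recurrent leaves}

Let $Y$ be a compact metric graph or singular flat surface with $\pi_1(Y)=\pi$.

\begin{dfn}[Leaf system]
A \emph{leaf system} $\L$ is a family of unit speed paths in $\tilde Y$, called
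leaves, which is closed under restriction, reversal and deck transformations.
It is \emph{$K$-recurrent at scale $r$} if the following holds. For each leaf
$I$ of length $\leq2r$, every leaf of length $Kr$ has a subleaf which is
pointwise within distance $1$ of a translate of $I$ or of its reverse.
\end{dfn}

For $0<\eps<1$ and $K\geq2$ put
$$\eta=\frac{\eps}{50K},\qquad\Lambda=\frac K\eta,\qquad N=2\lceil1/\eta\rceil .$$
We call $\L$ \emph{$(K,\eps)$-good up to scale $r_N$} if it is $K$-recurrent at
scales $r_0,\dots,r_N$ with $r_0\geq\Lambda$ and $r_{i+1}\geq\Lambda r_i$, and
if it contains a leaf of length $3Kr_N$.

Given a $1$-Lipschitz equivariant map $u$ from $\tilde Y$ to a metric tree, the
\emph{span} of a path is the distance between the images of its endpoints. Let
$rM(r)$ be the supremum of the spans of the leaves of length $r$. Then
$0\leq M\leq1$. Cutting a leaf into pieces shows that
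\begin{equation}\label{eq:subadd}
\text{a leaf of length $s$ has span}\ \leq sM(r)+r .
\end{equation}

\begin{lem}[One element controls all trees]\label{lem:onecurve}
Let $\L$ be $(K,\eps)$-good up to scale $r_N$. Then there are $P\geq1$ and
$g\in\pi$, moving some point of $\tilde Y$ by at most $P+2$, with the following
property. For every action of $\pi$ on a metric tree, with translation length
function $\ell$, and every $u$ as above,
$$M(r_N)\leq\ell(g)/P+\eps .$$
\end{lem}
\begin{proof}
\emph{Choice of $g$.} Take a leaf $J$ of length $3Kr_N$ and a leaf $I$ of
length $2r_N$. Each third of $J$ has a subleaf close to a translate of $I$ or
of its reverse, and two of these have the same orientation. After shifting the
parameter of $J$, we obtain $g\in\pi$ and $P\geq2r_N$ with
$$d(gJ(t),J(t+P))\leq2\qquad(0\leq t\leq2r_N).$$
Define $p:\R\to\tilde Y$ by $p=J$ on $[0,P)$ and $p(t+P)=gp(t)$. On every
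interval of length $\leq2r_N$, the map $p$ is pointwise within distance $2$ of
a leaf.

\emph{A scale at which $M$ is almost constant.} Now fix $u$. The $N/2$
differences $M(r_{i-1})-M(r_{i+1})$, for odd $i$, have sum at most $1$. Choose
$i$ for which the difference is at most $\eta$, and put $\mu=M(r_{i-1})$ and
$r=r_i$. By \eqref{eq:subadd},
$$M(r_N)\leq\mu+\eta,\qquad M(Kr)\geq M(r_{i+1})-\eta\geq\mu-2\eta .$$
So some leaf of length $Kr$ has span at least $(\mu-3\eta)Kr$. Consider a
subleaf of length $s$, and apply \eqref{eq:subadd} at scale $r_{i-1}$ to the two
complementary pieces. The subleaf has span at least $\mu s-3\eta Kr-2r_{i-1}$.

By recurrence, the same bound holds for all leaves of length $s\leq2r$, with an
additional error $2$. Passing from leaves to $p$ costs another $4$. Use
$r_{i-1}\leq\eta r$ and $1\leq\eta r$, and take the upper bound from
\eqref{eq:subadd}. With $\delta=11K\eta$ we get
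$$\bigl|\,d(u\,p(t),u\,p(t+s))-\mu s\,\bigr|\leq\delta r
\qquad(t\in\R,\ 0\leq s\leq2r).$$

\emph{No backtracking.} The points $y_j=u\,p(jr)$ have consecutive distances
at least $(\mu-\delta)r$, and consecutive segments overlap in length at most
$\frac32\delta r$. If $\mu>4\delta$, the overlaps at the two ends of each
segment are disjoint. Since we are in a tree, it follows that
$d(y_0,y_j)\geq j(\mu-4\delta)r$. Hence $\ell(g)\geq(\mu-4\delta)P$. This
inequality is trivial if $\mu\leq4\delta$. Finally, $4\delta+\eta\leq\eps$.
\end{proof}

\begin{prop}[Large gap]\label{prop:gap}
For each $C\geq1$ there is $C'$, independent of $K$ and $\eps$, such that the
following holds. Suppose that the identification $\pi_1(Y)=\pi$ is induced by a
$C$-Lipschitz map $Y\to Y_0$, and that $\L$ is $(K,\eps)$-good up to scale
$r_N$. Let $R\geq r_N/\eps$ and $\psi\in\Out(\pi)$ with $\|\psi\|\geq R/C$.
Suppose that each $\psi(h)$, $h\in A$, is freely homotopic in $Y$ to a loop made
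of at most $C$ projected leaves of length $\leq CR$ and at most $C$ other paths
of length $\leq C$. Then
$$\al_1(o,\psi o)\geq\log(1/\eps)-C'.$$
\end{prop}
\begin{proof}
The constants $C_i$ below depend only on $C$ and $\pi$. Take $g,P$ from
Lemma~\ref{lem:onecurve}. Then $\|g\|\leq C_1P$. For every $u$ as in the lemma
and every $h\in A$, \eqref{eq:subadd} gives
$$\ell(\psi(h))\leq C\bigl(CR\,M(r_N)+r_N\bigr)+C^2
\leq C_2R\bigl(\ell(g)/P+\eps\bigr).$$
For each divisorial valuation $v$ there is an equivariant map
$\tilde Y\to\mathcal T_v$ with Lipschitz constant at most $C_3\ord_vH$. If
$\ord_vH>0$, rescale the tree and apply the last inequality. If $\ord_vH=0$,
all translation lengths vanish. As $g$ and $P$ do not depend on $v$, we obtain
an inequality of nef divisors,
$$\psi H\leq C_4R\,(D_g/P+\eps H).$$
Square it and intersect with $H^{n-2}$. By \eqref{eq:sq} and \eqref{eq:Dg},
$$((\psi H)^2\cdot H^{n-2})\leq
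C_4^2R^2\bigl(2\eps\|g\|/P+\eps^2\bigr)(H^n)\leq C_5\eps R^2 .$$
By Lemma~\ref{lem:deg1}, $\om_1(o,\psi o)\geq\log R-C_6$. Since
$\al_1=2\om_1-\om_2$, the claim follows.
\end{proof}

It remains to accumulate large gaps along a geodesic.

\begin{lem}[Criterion]\label{lem:crit}
Let $\Ga<\Out(\pi)$ be finitely generated. Suppose that to each $\ga\in\Ga$ are
associated $T\geq|\ga|/C-C$ and elements $\ga_s\in\Ga$, $0\leq s\leq T$, with
$\ga_0=1$ and $\ga_T=\ga$, such that the following hold uniformly in $\ga$.

(a) $\log\|\ga_s^{-1}\ga_{s'}\|=s'-s+O(1)$ for $s\leq s'$.

(b) For every $E$ there is $T_0$ such that each subinterval of length $T_0$
contains $s<s'$ with $\al_1(\ga_so,\ga_{s'}o)\geq E$.

Then $\Ga$ is $1$-Anosov.
\end{lem}
\begin{proof}
By (a) and Lemma~\ref{lem:deg1}, $\om_1$ is additive up to a constant along
the family. By \eqref{eq:tri}, $\om_2$ is subadditive up to a constant. So
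there is $C_1$ such that every subdivision $0=s_0\leq\dots\leq s_m=T$ satisfies
$$\al_1(o,\ga o)\geq\sum_{i=1}^m
\bigl(\al_1(\ga_{s_{i-1}}o,\ga_{s_i}o)-C_1\bigr).$$
Apply (b) with $E=2C_1+1$ in $\lfloor T/T_0\rfloor$ consecutive intervals, and
use $\al_1\geq0$ on the remaining pieces. This gives
$\al_1(o,\ga o)\geq\lfloor T/T_0\rfloor-C_1$.
\end{proof}

\subsection{Mapping class groups}

Let $\Ga<\Mod(S)$ be convex cocompact. By \cite[Theorem 1.1]{FM}, its orbit map
to Teichm\"uller space is a quasiisometric embedding. Write the geodesic from
$Y_0$ to $\ga Y_0$ as a family $q_s$, $0\leq s\leq T$, of unit area quadratic
differentials, with the horizontal direction contracted by $e^{-s}$. By
quasiconvexity we can choose $\ga_s\in\Ga$ with $\ga_sY_0$ uniformly close to
the underlying surface of $q_s$.

The marked differentials $\ga_s^{-1}q_s$ stay in a compact set. So lengths in
$q_s$ are uniformly comparable to $\|\ga_s^{-1}(\cdot)\|$. Moreover, some curve
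in $\ga_s(A)$ has horizontal variation bounded below in $q_s$. Indeed, by the
common point argument above, the elements of $A$ cannot all be elliptic in the
dual tree of a nonzero measured foliation. When we flow back for time $t$,
horizontal variation is multiplied by $e^t$, and lengths by at most $e^t$. This
proves condition (a).

Suppose that (b) fails for some $E$. Then there are arbitrarily long geodesic
segments on which all the gaps are less than $E$. Consider all limits, in
moduli space, of differentials on these segments whose distance from the ends
tends to infinity. They form a nonempty compact flow invariant set. Choose a
minimal subset $\Omega$.

The number of distinct zeros is lower semicontinuous and flow invariant, so it
is constant on $\Omega$. Thus zeros do not collide, and the lengths of saddle
connections on $\Omega$ have a positive lower bound. In particular there are no
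horizontal saddle connections, since the flow would shrink them. Hence every
infinite horizontal half-leaf is dense.

\begin{lem}\label{lem:flat}
There is $K$ such that, for every $q\in\Omega$, the horizontal segments without
zeros form a leaf system which is $K$-recurrent at all scales $r\geq1$.
\end{lem}
\begin{proof}
Flowing for time $\log r$ reduces the claim to $r=1$, provided that the two
segments being compared differ by a vertical translation of size at most $1$.

Let $I$ be a horizontal segment of length $\leq2$. Translate it vertically in
both directions until it meets a zero. If this happens within distance $\delta$
on both sides, we find a saddle connection with horizontal extent $\leq2$ and
vertical extent $\leq2\delta$. For small $\delta$, the flow makes this saddle
connection too short for $\Omega$. So there is a uniform $\delta\in(0,1]$ such
that $I$ is a side of an immersed flat rectangle of height $\delta$ without
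zeros.

Next, there is $K_0$ such that each horizontal segment of length $K_0$ meets
the interior of each vertical segment of length $\delta$. Otherwise we can pass
to a limit in $\Omega$. The limit of the horizontal segments passes through at
most one zero, so it contains an infinite half-leaf. This half-leaf crosses the
limiting vertical segment transversally at a regular interior point. Such a
crossing persists before the limit, a contradiction.

Apply this to the central vertical segment of the rectangle. It shows that each
horizontal segment of length $K=K_0+4$ runs through the whole rectangle.
\end{proof}

Fix $q\in\Omega$ and denote its flow line by $q_t$. Translate the approximating
segments by mapping classes and pass to a subsequence. For a suitable marking
of $q$, this gives mapping classes $\psi_t$, $t\geq0$, with $\psi_0=1$, such that
$\psi_tY_0$ is uniformly close to the surface of $q_t$ and
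$$\al_1(o,\psi_to)<E .$$
As in the proof of (a), $\|\psi_t\|$ is comparable to $e^t$.

By compactness of $\Omega$, each $\psi_t(h)$, $h\in A$, is represented in $q_t$
by boundedly many horizontal and vertical segments of bounded length which
avoid the zeros. In $Y=q$, the horizontal ones have length $O(e^t)$ and the
vertical ones have length $O(1)$. By Lemma~\ref{lem:flat},
Proposition~\ref{prop:gap} applies with $R=e^t$, for any $\eps$ and all large
$t$. Its constant does not depend on $\eps$ or $t$. For small $\eps$ this
contradicts the bound $E$. So (b) holds, and $\Ga$ is $1$-Anosov.

\subsection{Outer automorphisms of free groups}

Let $\Ga<\Out(F_\rho)$ be convex cocompact, and let $\F$ be the free factor
graph. We use Outer space with its Lipschitz metric, and normalize graphs to
have volume one. Any two points are joined by a geodesic consisting of a
rescaling path inside one simplex followed by a folding path \cite[\S2]{BF}.

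We also need the stability theorem of Dowdall and Taylor
\cite[Theorem 4.1]{DT}. Let a quasigeodesic in the thick part of Outer space
project to a quasigeodesic in $\F$. Then every geodesic with the same endpoints
is uniformly Hausdorff close to it in the symmetrized metric, and also projects
to a uniform quasigeodesic in $\F$.

Apply this to the orbit of a word geodesic from $\ga$ to $1$. The rescaling
part has bounded projection to $\F$ and hence bounded length. We obtain a
folding path $G_s$, $0\leq s\leq T$, from near $\ga Y_0$ to $Y_0$. Each $G_s$
is uniformly close to a point of $\Ga Y_0$, the projection to $\F$ is a uniform
quasigeodesic, and $T\geq|\ga|/C-C$. Let $\ga_{T-s}Y_0$ be the chosen orbit
point near $G_s$. The Lipschitz distance from $\psi Y_0$ to $Y_0$ is
$\log\|\psi\|+O(1)$, so condition (a) holds.

The folding maps $G_s\to G_{s'}$ stretch edges by $e^{s'-s}$. A path is
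\emph{legal} if all its later images are immersed. Edges are legal, and so are
images of legal paths. Every $G_s$ has fewer than $3\rho$ edges, so it has one
of length at least $1/(3\rho)$.

\begin{lem}\label{lem:pos}
There is $h>0$ such that, if $s'-s\geq h$, the image in $G_{s'}$ of any legal
path of length $\geq1/(3\rho)$ in $G_s$ crosses every edge at distance $\geq1$
from the ends of the image.
\end{lem}
\begin{proof}
After a bounded time the path has length at least $9$, so we may assume that
its length is $9$. Its middle third passes twice in the same direction through
an interior point of some edge. This gives a legal loop $z$ of length at most
$3$.

Suppose that the image of $z$ misses an edge of $G_{s'}$. Then $z$ lies in a
proper free factor carried by a subgraph of $G_{s'}$. The smallest free factor
containing $z$ is therefore uniformly close in $\F$ to the projection of
$G_{s'}$. It is also uniformly close to the projection of $G_s$, because
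$\ga_{T-s}^{-1}(z)$ belongs to a fixed finite list of conjugacy classes. This
bounds $s'-s$.

Beyond this bound the image of $z$ meets every edge. Edges have length at most
$1$, so the two outer thirds complete the crossings and provide the margin.
\end{proof}

From now on we use the times in $h\Z$, and write $G_i$ for $G_{ih}$ and
$\theta=e^h\geq2$, enlarging $h$ if necessary. For $1\leq j\leq i$ let $W(j,i)$
be the set of unoriented edge paths of length at most $4$ in $G_i$ which occur
in the image of an edge of $G_{i-j}$. By Lemma~\ref{lem:pos},
$W(j,i)\subset W(j+1,i)$. The graphs are uniformly thick, so these sets have at
most $N_0$ elements, for some uniform $N_0$.

\begin{lem}\label{lem:graphrec}
Let $j<F$, $i_0\geq1$ and $i_1=i_0+F-1$. Put $Y=G_{i_1}$, and let $\L$ consist
of the subpaths of images in $\tilde Y$ of edges of $\tilde G_{i_0}$. If
$i_0+j+1\leq i\leq i_1$, $i\geq F$ and $W(j,i)=W(F,i)$, then $\L$ is
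$K$-recurrent at scale $r=\theta^{i_1-i}$, where $K=\theta^{j+1}$.
\end{lem}
\begin{proof}
A leaf $I$ of length $\leq2r$ comes from a path of length $\leq2$ in
$\tilde G_i$ inside the image of an edge $e$ of $\tilde G_{i_0}$. Complete this
path to an edge path $I'$ of length $\leq4$. By Lemma~\ref{lem:pos}, $e$ lies
with margin $1$ in the image of an edge of $\tilde G_{i_0-1}$. So $I'$ projects
to an element of
$$W(i-i_0+1,i)\subset W(F,i)=W(j,i).$$
A leaf $J$ of length $Kr$ comes from a legal path of length $1$ in
$\tilde G_{i-j-1}$. That path maps over every edge of $G_{i-j}$, and hence over
every element of $W(j,i)$. Thus $J$ contains a translate of $I$ or of its
reverse.
\end{proof}

We now verify (b). Fix $\eps$. For each $j$ put $K=\theta^{j+1}$, with the
associated numbers $\Lambda,N$, and choose $F=F(j)>j+1$ large enough for the
following. In any block $i_0<i\leq i_1=i_0+F-1$, any set containing at least
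half of the integers has $N+1$ elements $i\geq i_0+j+1$ whose scales
$\theta^{i_1-i}$, arranged as $r_0<\dots<r_N$, satisfy
$$r_0\geq\Lambda,\qquad r_{m+1}\geq\Lambda r_m,\qquad
\theta^{F-1}\geq\max(9\rho K,1/\eps)\,r_N .$$
Such an $F$ exists because these conditions only require margins and
separations which do not depend on $F$.

Define $j_1=1$ and $j_{\nu+1}=F(j_\nu)$ for $1\leq\nu\leq2N_0$. Call an index
$i\geq j_{2N_0+1}$ \emph{$\nu$-stable} if $W(j_\nu,i)=W(j_{\nu+1},i)$. The sets
increase and have at most $N_0$ elements, so each $i$ is $\nu$-stable for at
least half of the values of $\nu$.

Take an interval of indices above $j_{2N_0+1}$ whose length is the product of
the numbers $F(j_\nu)-1$. For some $\nu$, at least half of its indices are
$\nu$-stable. The same is then true for one of its blocks $i_0<i\leq i_1$ of
length $F(j_\nu)-1$. By Lemma~\ref{lem:graphrec} and the choice of $F$, the
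associated leaf system is $(K,\eps)$-good up to a scale $r_N\leq\eps R$, where
$R=\theta^{i_1-i_0}$. The required long leaf comes from the longest edge of
$G_{i_0}$.

Put $s=T-i_1h$, $s'=T-i_0h$ and $\psi=\ga_s^{-1}\ga_{s'}$, and translate the
marking of $Y=G_{i_1}$ by $\ga_s^{-1}$. Each element of $\ga_{s'}(A)$ is a loop
of boundedly many edges in $G_{i_0}$. Its image in $Y$ consists of boundedly
many leaves of length $\leq R$. By (a), $\|\psi\|$ is comparable to $R$. So
Proposition~\ref{prop:gap} gives
$$\al_1(\ga_so,\ga_{s'}o)\geq\log(1/\eps)-C',$$
with $C'$ independent of $\eps$. The argument used only a piece of the folding
path of length bounded in terms of $\eps$, and it applies to any piece of that
length. This proves (b) and completes the proof of Theorem~\ref{thm:D}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:E}]
(i) In a convex cocompact group the elements of infinite order are
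pseudo-Anosov \cite{FM}, so one direction follows from Theorem~\ref{thm:D}.
Conversely, let $\Ga$ be $1$-Anosov. By \eqref{eq:concave}, $\om_1(o,\ga o)$
grows linearly in $|\ga|$. By \eqref{eq:tri} it is at most linear in the word
length of $\Mod(S)$. So $\Ga$ is undistorted. A finitely generated undistorted
subgroup whose elements of infinite order are pseudo-Anosov is convex cocompact
\cite{BBKL}.

(ii) Such an element $f$ generates a convex cocompact cyclic group
\cite{FM,BF}. Divide $\gap_1(f^m)\geq am-b$ by $m$ and let $m\to\infty$.
\end{proof}

\end{document}
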